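# On the finiteness conjecture for gradient flows: Uniform non-oscillation for trajectories of definable potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a locally Lipschitz potential $f$ and a set $A$ are definable in a polynomially bounded o-minimal structure, then the number of visits of a gradient trajectory of $f$ to $A$ is bounded by a constant. The constant does not depend on the trajectory and is uniform in definable families. This settles the finiteness (non-oscillation) conjecture of Moussu and Kurdyka for analytic gradients in every dimension. It also shows that trajectories have bounded total curvature and possess limit tangents. For arbitrary o-minimal structures we bound the length of the spherical projection by a single constant, valid for all trajectories and all reference points, again for nonsmooth potentials. Both results apply to the training of ReLU networks.

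## 1 Introduction and main results

Do, Jentzen, & Kuckuck [5, Theorem 1.1] recently proved that the spherical projection of a gradient flow (GF) trajectory of a definable $C^1$-potential has finite length. In this work we make that estimate uniform and remove the smoothness assumption. For polynomially bounded structures we also replace the spherical projection by an arbitrary bounded definable map.

Let $U\subseteq\mathbb R^n$ be open and let $f\colon U\to\mathbb R$ be locally Lipschitz with Clarke subdifferential $\partial f$. A *GF trajectory* of $f$ is a locally absolutely continuous curve $\gamma\colon I\to U$, defined on an interval, with $\gamma'\in-\partial f(\gamma)$ almost everywhere. For $f\in C^1$ these are the solutions of $\gamma'=-\nabla f(\gamma)$. Trajectories need not be unique or bounded.

### 1.1 Non-oscillation and uniform spherical length of GF trajectories

Definability refers to a fixed o-minimal expansion of the real field. The structure is *polynomially bounded* if every definable function of one variable grows at most polynomially at infinity. Examples are the semialgebraic sets and the globally subanalytic sets $\mathbb R_{\mathrm{an}}$. A family $(f_p)$ or $(A_p)$ is *definable* if it is definable jointly with its parameter $p$.

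**Theorem 1.1.** *Assume that the structure is polynomially bounded, let $(f_p)$ be a definable family of locally Lipschitz functions on open subsets of $\mathbb R^n$, and let $(A_p)$ be a definable family of subsets of $\mathbb R^n$. Then there exists $N\in\mathbb N$ such that for every $p$ and every GF trajectory $\gamma$ of $f_p$ the set $\gamma^{-1}(A_p)$ has at most $N$ connected components.*

**Theorem 1.2.** *Let the o-minimal structure be arbitrary and let $(f_p)$ be a definable family of locally Lipschitz functions on open subsets of $\mathbb R^n$. Then there exists $L\in\mathbb R$ such that for every $p$, every $\vartheta\in\mathbb R^n$, and every GF trajectory $\gamma$ of $f_p$ it holds that*
$$\int_{\{\gamma\ne\vartheta\}}\left|\frac{d}{dt}\,\frac{\gamma(t)-\vartheta}{|\gamma(t)-\vartheta|}\right|dt\le L .$$

The set $\gamma^{-1}(\vartheta)$ is an interval, by (2.1) below. Hence Theorem 1.2 contains [5, Theorem 1.1].

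**Corollary 1.3.** *In the setting of Theorem 1.1, let $(h_p)$ be a definable family of real functions on $\mathbb R^n$. Then the time interval of every GF trajectory $\gamma$ of $f_p$ is a union of a uniformly bounded number of intervals on which $h_p\circ\gamma$ is monotone. In particular, for $C^1$-potentials the unit tangent $\gamma'/|\gamma'|$, taken to be $0$ where $\gamma'=0$, has uniformly bounded variation and has a limit at both ends of the time interval.*

**Corollary 1.4.** *Let $f$ be an analytic function on an analytic Riemannian manifold $M$, let $\gamma\colon[0,\infty)\to M$ be a convergent gradient trajectory of $f$, and let $A\subseteq M$ be subanalytic. Then $\gamma^{-1}(A)$ has finitely many connected components. If $\gamma$ is not constant, then its unit tangent has a limit.*

### 1.2 Related work and new contributions

Kurdyka, Mostowski, & Parusiński [13] proved Thom's gradient conjecture for analytic potentials. They also obtained a uniform bound for the spherical lengths of the trajectories that converge to a given point. Kurdyka & Parusiński [14] treated polynomially bounded structures. The work [5] covers all o-minimal structures, includes trajectories that escape to infinity, and gives a uniform bound near a fixed reference point.

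The first assertion of Corollary 1.4 is the *finiteness conjecture* of Moussu and Kurdyka; see [13, Section 2] and [12, Conjecture (F)]. The existence of limit tangents is listed as an open problem in [13, Section 2]. Non-oscillation was known in the plane [13, Proposition 2.1], in special three-dimensional cases [16, 8, 9], and on isolated surface singularities [10]. The general case is reported as open in [5, Section 1.2].

We use several earlier ideas.

- Selecting a point of almost minimal slope on each level set goes back to Kurdyka [12] and D'Acunto & Kurdyka [3].
- Proposition 4.1 adapts the weighted and truncated Lyapunov function of [5, Proposition 5.3] from one radial variable to a base of any dimension.
- Comparing distances to sets of successive dimensions is familiar from Mostowski's Lipschitz stratifications [15].

The main new ingredients are the cap charts of Section 3 and the glued energy barriers of Section 6.

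We do not prove Theorem 1.1 for structures in which the exponential function is definable. Polynomial boundedness enters only through Lemma 2.1(ii). Our constants are not explicit.

### 1.3 Consequences for the training of neural networks

Fix a network architecture, a sample size, and locally Lipschitz definable activation and loss functions. The empirical risk is then a definable family, with the data as parameter.

Theorem 1.2 therefore gives directional convergence of every training flow. This covers ReLU networks with the logistic or cross-entropy loss, whereas [5] requires $C^1$ activations and [11] requires homogeneity.

For ReLU networks with a semialgebraic loss, Theorem 1.1 bounds the number of changes of the activation pattern, independently of the data and the initialization.

### 1.4 Outline of the proof and structure of this article

A bounded definable function $h$ satisfies $|\nabla h|\le C/\operatorname{dist}(\cdot,B)$ for some definable set $B$ of dimension less than $n$. We bound the variation of $h\circ\gamma$ by induction on $\dim B$. The induction hypothesis confines the problem to a thin tube around a smooth piece of $B$, with coordinates $(y,r,\theta)$ for the foot point, the distance, and the normal direction.

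Sections 2–4 provide derivative estimates, two systems of coordinates, and a Lyapunov-type inequality. Together they yield Theorem 1.2.

Section 5 shows that each normal sphere carries finitely many distinguished energy levels. A wide gap between two levels can only be crossed downwards, and between wide gaps the motion of $(y,r)$ is almost autonomous. This controls the trajectory away from finitely many hypersurfaces $r=R(y)$, which we call *horns*.

Section 6 bounds the number of passages across a horn. For this we extend the energy barriers to its interior along spherical caps. Section 7 completes the induction.

## 2 Derivative estimates for definable functions

In this section we fix conventions and prove two lemmas that are used throughout.

### 2.1 Conventions

**Parameters.** We suppress $p$ and all auxiliary parameters. "Definable" always means definable jointly with the parameters. The words "bounded" and "boundedly many", and the letter $C$, refer to bounds that are independent of all parameters and of $\gamma$. Cell decomposition, definable choice, and the monotonicity theorem hold in this uniform sense [6].

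It suffices to consider compact time intervals. Replacing $f$ by $Tf$, with $T>0$ a parameter, we assume that $I=[0,1]$.

**Exceptional sets and tuples.** An *exceptional set* $Z$ is a closed definable set with empty interior. It is always taken to contain the boundary of the domain under consideration. A statement holds *generically* if it holds outside an exceptional set. By enlarging $Z$ we can arrange, on each component of its complement, that:

- finitely many given definable maps are $C^3$;
- finitely many given definable conditions have constant truth value;
- finitely many given bounded definable functions oscillate by less than a prescribed constant.

A *tuple* is a bounded definable map $g$ into some $\mathbb R^l$. To enlarge a tuple is to append components to it.

**Gradients.** We write $\nabla f(x)$ for the element of $\partial f(x)$ of least norm. It is definable and locally bounded. We use the following chain rule [4, Section 5]: if $f$ is definable and locally Lipschitz and $\sigma$ is an absolutely continuous curve, then for almost all $t$ it holds that $(f\circ\sigma)'(t)=\langle v,\sigma'(t)\rangle$ for all $v\in\partial f(\sigma(t))$. Consequently, almost everywhere along a trajectory,
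$$\gamma'=-\nabla f(\gamma),\qquad (f\circ\gamma)'=-|\gamma'|^2. \tag{2.1}$$
Applying the chain rule on coordinate lines shows that $d(f\circ\sigma)=\langle\nabla f(\sigma),d\sigma\rangle$ holds generically for every definable map $\sigma$ of several variables.

### 2.2 Estimates away from an exceptional set

The first lemma is of a standard type.

**Lemma 2.1.** *Let $h$ be a definable function on an open subset of $\mathbb R^m$. Then there exists an exceptional set $Z$ such that for all $u$ in the domain and all $0<s\le\operatorname{dist}(u,Z)$:*

1. *(i) $s|\nabla h(u)|$ is at most $C$ times the oscillation of $h$ on the open ball of radius $s$ around $u$;*
2. *(ii) if the structure is polynomially bounded, then $s|\nabla h(u)|\le C|h(u)|$.*

*Proof.* Choose $Z$ so that, off $Z$, the function $h$ is $C^2$ and all $\partial_ih$ and $\partial_i^2h$ have locally constant sign. On the open segment of half-length $s$ through $u$ in the $i$-th direction, $|\partial_ih|$ is monotone. Integrating over the half on which it is larger gives (i).

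For (ii) we use the preparation theorem [7, Theorem 2.1]. The domain is covered by finitely many definable sets on which $h=a\,|u_i-b|^\lambda v$. Here $\lambda$ is a constant, $a$ and $b$ are definable functions of the remaining variables and the parameters, $u_i\neq b$, and $\frac12\le v\le\frac32$. Add the boundaries of these sets to $Z$. Then $|h|\le C|h(u)|$ on the middle half of the segment, and the previous argument applies there. ∎

Let $\mathcal U\subseteq\mathbb R^m$ be open and definable and let $\rho\colon\mathcal U\to(0,\infty)$ be definable. We call $u$ *remote* from $Z$ if $\operatorname{dist}(u,Z)\ge\rho(u)/4$. By Lemma 2.1(i), for every tuple $g$ and every constant $\varepsilon>0$ we can enlarge $Z$ so that
$$\rho\|dg\|\le\varepsilon\quad\text{at remote points.} \tag{2.2}$$

**Lemma 2.2.** *Let $\Xi\subseteq\mathcal U\times\mathbb R^l$ and $\alpha\colon\Xi\to(\mathbb R^m)^*$ be definable. Assume for every definable section $\sigma$ of $\Xi$ that $\alpha(u,\sigma(u))$ is generically a linear combination, with bounded coefficients, of the differentials of the components of a tuple. Then there exist a tuple $g$ and an exceptional set $Z$ such that*
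$$|\alpha(u,a)\xi|\le|dg\,\xi|$$
*for all $(u,a)\in\Xi$ and all $\xi$, provided that $u\notin Z$ and $\rho\|dg\|<1$ at $u$.*

*Proof.* Put $\hat\alpha=\alpha/\max\{1,\rho|\alpha|\}$. For fixed $u$ these covectors form a bounded set. Partition $\mathcal U$ according to the dimension $i$ of its span. Choose $i$ definable sections for which the volume spanned by the values of $\hat\alpha$ is at least half of its supremum.

By Cramer's rule every $\hat\alpha(u,a)$ is a combination of these values with coefficients of modulus at most $2$. The hypothesis thus yields a tuple with $|\hat\alpha\xi|\le|dg\,\xi|$ for generic $u$. If $\rho\|dg\|<1$, then $\rho|\hat\alpha|<1$, and hence $\hat\alpha=\alpha$. ∎

For example, let $H(u,w)$ be a bounded definable $C^1$-function, with $w$ ranging in a bounded set. Along a section $w(u)$ we have $\partial_uH=d(H(u,w(u)))-\langle\nabla_wH,dw\rangle$. Under the proviso of Lemma 2.2 we therefore obtain
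$$|\partial_uH\,\xi|\le(1+|\nabla_wH|)\,|dg\,\xi|. \tag{2.3}$$

## 3 Radial-angular systems around a definable manifold

In this section we describe the coordinates in which we study the flow. The structure is arbitrary.

### 3.1 Charts and their equations of motion

**Definition 3.1.** A *chart* is a definable $C^1$-map $\Phi\colon\mathcal U\times\Sigma\to\mathbb R^n$ together with a definable radius $\rho\colon\mathcal U\to(0,\infty)$. The base $\mathcal U\subseteq\mathbb R^m$ is open and carries a definable Riemannian metric that is uniformly equivalent to the Euclidean one. The fibre $\Sigma$ is a unit sphere or a closed unit ball. We require:

- **(C1)** $C^{-1}\rho|\delta|\le|\partial_w\Phi\,\delta|\le C\rho|\delta|$ for all tangent vectors $\delta$ of $\Sigma$.
- **(C2)** $\partial_u\Phi=J+\rho A$, where $J$ is an isometry onto the orthogonal complement of the range of $\partial_w\Phi$, and $S=J^{\mathsf T}A$ is symmetric.
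- **(C3)** $|A\xi|\le|dg_0\,\xi|$ for a $C^1$ tuple $g_0$ with $\rho\|dg_0\|\le\frac12$.

An *arc* is an absolutely continuous lift $(u(t),w(t))$ of $\gamma$ over a compact time interval.

All tuples $g$ on a chart are understood to contain $g_0$. Put $F=f\circ\Phi$, and define $\partial_uF$, $\nabla_uF$, and $\nabla_wF$ by applying the chain rule formally to $\nabla f$. Let $\Pi$ be the orthogonal projection onto the range of $\partial_w\Phi$, and set
$$V=-(1+\rho S)^{-1}J^{\mathsf T}\nabla f,\qquad G=\rho|\Pi\nabla f|+\rho^2,\qquad \eta=1+|dg\,V|.$$

**Lemma 3.2.** *It holds that $|\nabla_wF|\le CG$ and*
$$|V+\nabla_uF|\le3\rho\eta+G\|dg\|. \tag{3.1}$$
*Almost everywhere along an arc it holds that $u'=V$ and*
$$|w'|\le C\Big(\frac G{\rho^2}+\eta\Big),\qquad F'\le\partial_uF\,V-\frac{G^2}{\rho^2}+2G\eta. \tag{3.2}$$

*Proof.* The first claim follows from (C1). Since $\nabla f=JJ^{\mathsf T}\nabla f+\Pi\nabla f$ and $S$ is symmetric,
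$$\nabla_uF=(J+\rho A)^{\mathsf T}\nabla f=-(1+\rho S)^2V+\rho A^{\mathsf T}\Pi\nabla f .$$
With $|SV|\le|dg_0V|$ and $\rho\|S\|\le\frac12$ this gives (3.1).

Next apply $J^{\mathsf T}$ and $\Pi$ to $(J+\rho A)u'+\partial_w\Phi\,w'=-\nabla f$. We obtain $u'=V$ and $\partial_w\Phi\,w'=-\Pi\nabla f-\rho\Pi AV$. This bounds $|w'|$ and shows that
$$F'=\partial_uF\,V-|\Pi\nabla f|^2-\rho\langle\Pi\nabla f,AV\rangle .$$
Finally, $|\Pi\nabla f|^2\ge G^2/\rho^2-2G$. ∎

**Lemma 3.3.** *Let $\mu(u,e)=\inf\{G(u,w):F(u,w)=e\}$. Then $\int_{\mathbb R}de/\mu(u,e)\le C$. Moreover, there exist definable functions $E_1\le\dots\le E_q$ on $\mathcal U$, called the levels of the chart, with $\min_i|F-E_i|\le CG$.*

*Proof.* Treat $u$ as a parameter. Choose definably a point $\zeta(e)$ with $F(\zeta(e))=e$ and $G(\zeta(e))\le2\mu(e)$. After removing boundedly many points $E_i$, the set of values of $F$ consists of open intervals on which:

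- $\zeta$ is $C^1$ and has monotone coordinates;
- $G\circ\zeta$ is monotone;
- $1=\langle\nabla_wF,\zeta'\rangle\le CG(\zeta)|\zeta'|$.

Hence $\int de/G(\zeta(e))\le C$, which proves the first claim. Now integrate from a given $e$ in the direction in which $G\circ\zeta$ does not increase. This shows that the endpoint of the interval in that direction lies within $C\mu(e)$ of $e$. ∎

### 3.2 The sphere chart and the cap charts

Let $B\subseteq\mathbb R^n$ be the graph of a definable $C^3$-map with bounded derivative over an open set $Y\subseteq\mathbb R^j$, where $0\le j<n$. We identify $B$ with $Y$ and use the induced metric. Let $Q(y)\colon\mathbb R^{n-j}\to(T_yB)^\perp$ be a definable $C^2$ family of isometries.

The *sphere chart* has base points $u=(y,r)$ with $r>0$ and $r\|dQ\|<\frac12$. It carries the product metric, its radius is $\rho=r$, and
$$\Phi(y,r,\theta)=y+rQ(y)\theta,\qquad|\theta|=1.$$

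A *horn* is a definable function $R\colon Y\to(0,\infty)$. Put $v=\nabla R\in T_yB$. The *cap chart* of $R$ has radius $\rho=R$ and is given for $|w|\le1$ by
$$\Phi(y,w)=y+R(y)\Psi,\qquad\Psi=Qw+\kappa v,\qquad\kappa=\frac{1-|w|^2}{1+\sqrt{1+|v|^2(1-|w|^2)}} .$$
Its base is the open set on which $R$ is $C^2$, $|v|<1$, and $R\|dg_0\|<\frac12$, where $g_0$ is a large constant multiple of $(Q,v)$. The base carries the metric $|\xi|^2+\langle v,\xi\rangle^2$, that is, the metric of the graph of $R$ in $(y,r)$-space.

On $|w|=1$ we have $\kappa=0$. Thus *the boundary of the cap over $y$ is exactly the normal sphere over $(y,R(y))$.*

**Lemma 3.4.** *The sphere chart and the cap charts satisfy (C1)–(C3).*

*Proof.* For the sphere chart take $J(\xi,s)=\xi+sQ\theta$, $A(\xi,s)=dQ(\xi)\theta$, and $g_0=Q$. Then $\langle J(\xi,s),A(\tilde\xi,\tilde s)\rangle=\langle\xi,dQ(\tilde\xi)\theta\rangle$. Up to sign this is a component of the second fundamental form of $B$, so it is symmetric. The other conditions are immediate.

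For a cap chart take $J\xi=\xi+\langle v,\xi\rangle\Psi$ and $A=\partial_y\Psi$. The definition of $\kappa$ gives
$$|\Psi|^2+2\kappa=1,\qquad\langle\xi,\Psi\rangle=\kappa\langle v,\xi\rangle .$$
Hence $|J\xi|^2=|\xi|^2+\langle v,\xi\rangle^2$. Differentiating the first identity in $w$ gives $\langle J\xi,\partial_w\Psi\rangle=0$. Differentiating it in $y$ gives
$$\langle J\xi,A\tilde\xi\rangle=\langle\xi,dQ(\tilde\xi)w\rangle+\kappa\langle\xi,dv(\tilde\xi)\rangle .$$
This is symmetric, because the last term is $\kappa$ times the Hessian of $R$. Conditions (C1) and (C3) hold because $v\perp Qw$ and $\Psi$ is a smooth function of $(Q,v,w)$. ∎

## 4 A Lyapunov-type estimate and uniform spherical length

In this section we bound the motion in the fibre by the variation of finitely many bounded functions on the base. The structure is still arbitrary.

**Proposition 4.1.** *For every chart there exist a tuple $g$, an exceptional set $Z$, and $\varepsilon>0$ such that every arc along which $u\notin Z$ and $\rho\|dg\|\le\varepsilon$ satisfies*
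$$\int\frac G{\rho^2}\,dt\le C+C\int\eta\,dt .$$

*Proof.* We enlarge $g$ and $Z$ in the course of the proof. Estimates are asserted at points with $u\notin Z$ and $\rho\|dg\|\le\varepsilon$.

*Step 1: fast and slow points.* If two sections satisfy $F(u,w(u))=F(u,\tilde w(u))$, then differentiation expresses the difference of the two values of $\partial_uF$ through $dw$ and $d\tilde w$. Lemma 2.2 therefore gives a tuple $g_1$, containing $g_0$, such that
$$|(\partial_uF-\widetilde{\partial_uF})\xi|\le(G+\tilde G)\,|dg_1\xi| \tag{4.1}$$
for any two points over the same $u$ with the same value of $F$. Here a tilde denotes evaluation at the second point.

Put $\eta_1=1+|dg_1V|$. Call a point *fast* if $G\ge6\rho^2\eta_1$ and *slow* otherwise. For two points as above, (3.1) and (4.1) give
$$\eta_1\le\tilde\eta_1+\frac\varepsilon\rho|V-\tilde V|\le\tilde\eta_1+3\varepsilon(\eta_1+\tilde\eta_1)+2\varepsilon^2\,\frac{G+\tilde G}{\rho^2}.$$
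For small $\varepsilon$ it follows that
$$G\le2\tilde G\quad\text{if the first point is slow and the second is fast.} \tag{4.2}$$

*Step 2: energy coordinates.* Whenever the set $\{F(u,\cdot)=e\}$ contains a fast point, choose definably a fast point $\zeta(u,e)$ in it at which $G$ is at most twice its infimum over these fast points. Put $\nu=G(u,\zeta)$.

Over each component of the complement of $Z$, cell decomposition splits the domain of $\zeta$ into boundedly many graphs $e=M(u)$ and open bands. On each band we arrange that $\zeta$ and $\nu$ are $C^2$, that the chain rule holds for $F(u,\zeta(u,e))=e$, and that each $\partial_e\zeta_i$ has a constant sign $\sigma_i$.

Fix a band. The bounded function $\sum_i\sigma_i\zeta_i$ has positive $e$-derivative. For each $u$ normalize it affinely to a coordinate $z\in(0,1)$. After enlarging $Z$, the inverse $e=E(u,z)$ is $C^2$. Regard $\zeta$ and $\nu$ as functions of $(u,z)$. Then $|\partial_z\zeta|\le C$ and
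$$\partial_zE=\langle\nabla_wF,\partial_z\zeta\rangle,\qquad\partial_uE=\partial_uF+\langle\nabla_wF,\partial_u\zeta\rangle,$$
with the derivatives of $F$ taken at $\zeta$. In particular, the weight $\omega=\partial_zE/\nu$ satisfies $0<\omega\le C$.

Apply (2.3) to $\zeta$ and to $\omega$. Since $\omega(u,\cdot)$ has boundedly many intervals of monotonicity, we obtain
$$|(\partial_uE-\partial_uF(u,\zeta))\xi|\le C\nu|dg\,\xi|,\qquad\int_0^1|\partial_u\omega\,\xi|\,dz\le C|dg\,\xi|. \tag{4.3}$$

*Step 3: dissipation in a band.* While $(u,F)$ lies in the band, write $F=E(u,z)$ along the arc. By (3.2), (4.1), and (4.3),
$$\omega z'=\frac{F'-\partial_uE\,V}\nu\le\frac{3G\eta_1-G^2/\rho^2}\nu+C\eta .$$
At a fast point we have $G\ge\nu/2$, so the last fraction is at most $-G/(4\rho^2)$. At a slow point it is at most $6\eta_1$ by (4.2), and $G/\rho^2\le6\eta_1$. In both cases
$$\omega z'\le-\frac G{4\rho^2}+C\eta .$$

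Extend $z$ by $0$ below the band and by $1$ above it, and let $z_\delta$ be its truncation to $[\delta,1-\delta]$. Then $z_\delta$ is absolutely continuous along the arc, and $z_\delta'=0$ almost everywhere outside $\{\delta<z<1-\delta\}$. By (4.3), the bounded function $\Theta=\int_0^{z_\delta}\omega(u,s)\,ds$ is absolutely continuous with $\Theta'\le\omega z_\delta'+C\eta$. Integrate and let $\delta\to0$. The times spent in the band contribute at most $C+C\int\eta$ to $\int G/\rho^2$.

*Step 4: the remaining times.* For each graph $e=M(u)$, Lemma 2.2 gives $|(\partial_uF-dM)\xi|\le G|dg\,\xi|$ at all points with $F=M$. At almost every time with $F=M(u)$ we have $F'=dM\,V$, and (3.2) then yields $G/\rho^2\le3\eta$. At all times not yet considered the point is slow, so $G/\rho^2\le6\eta$. ∎

*Proof of Theorem 1.2.* Take $B=\{\vartheta\}$ and $r=|\gamma-\vartheta|$. We first show for all $R>0$ that
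$$\int_{\{r\le R\}}|\gamma'|\,dt\le CR. \tag{4.4}$$
The cap chart of the constant horn $R$ is the ball of radius $R$, and $G=R|\nabla f|+R^2$ there. Times with $|\nabla f|\le R$ contribute at most $R$. At the other times (2.1) gives $|\gamma'|\le-2R\,(f\circ\gamma)'/\mu(f\circ\gamma)$. Since $f\circ\gamma$ is monotone, Lemma 3.3 proves (4.4).

Now apply Proposition 4.1 and (2.2) to the sphere chart, whose base is $(0,\infty)$. The set $Z$ has boundedly many points. We add a parameter $\delta>0$ to it and arrange that each $|g_i'|$ is monotone on the complementary intervals. It suffices to bound $\int_{\{r\ge\delta\}}|\theta'|$ uniformly in $\delta$.

By (4.4), the times at which $r\in[s/2,2s]$ for some $s\in Z$ contribute at most $C$. Every non-remote radius lies in $[4s/5,4s/3]$ for some $s\in Z$. Hence (4.4) also shows that the remaining times with $r\ge\delta$ are covered by boundedly many remote arcs. On each of them, (3.2) and Proposition 4.1 give
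$$\int|\theta'|\,dt\le C+C\int|g'(r)|\,|r'|\,dt .$$
For remote $r$, monotonicity gives $|g_i'(r)|\le\frac4r\int_{3r/4}^{5r/4}|g_i'|$. By Tonelli's theorem and (4.4),
$$\int|g_i'(r)||r'|\,dt\le C\int_0^\infty\frac{|g_i'(s)|}s\int_{\{r\le2s\}}|\gamma'|\,dt\,ds\le C\int_0^\infty|g_i'(s)|\,ds\le C .$$
This completes the proof. ∎

## 5 Energy barriers and the motion of the base point

From now on the structure is polynomially bounded. In this section we fix a chart with levels $E_1\le\dots\le E_q$ and *gaps* $W_i=E_{i+1}-E_i$. We show that the variation of every tuple along remote arcs is bounded.

**Lemma 5.1.** *There exists an exceptional set such that, over remote base points, it holds for all $i$ and $l$ that*
$$|\nabla_uF-\nabla E_i|\le C\,\frac{G+|F-E_i|}\rho,\qquad|\nabla E_i-\nabla E_l|\le C\,\frac{|E_i-E_l|}\rho .$$

*Proof.* The second estimate is Lemma 2.1(ii). For the first put $\Gamma=\rho|\nabla_uF-\nabla E_i|/(G+|F-E_i|)$. For a parameter $s>0$ choose a section $w(u)$ on which $\Gamma\ge\min\{s,\frac12\sup_w\Gamma\}$. The function $h=F(u,w(u))-E_i$ generically satisfies
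$$\nabla h=\nabla_uF-\nabla E_i+(dw)^{\mathsf T}\nabla_wF .$$
Lemma 2.1 gives $\rho|\nabla h|\le C|h|$ and $\rho\|dw\|\le C$ at remote points. Thus $\Gamma\le C_1$ on the section, where $C_1$ does not depend on $s$. Taking $s=2C_1$ yields $\sup_w\Gamma\le2C_1$. ∎

**Lemma 5.2 (Barriers).** *Let $E$ and $W>0$ be definable functions on a subset of the base, let $z=(F-E)/W$, and let $C_0\ge1$. Then there exist $g$, $Z$, $K$, and $\varepsilon>0$ such that, along every arc, $z'<0$ at almost every time at which $u\notin Z$, $\rho\|dg\|\le\varepsilon$, and*
$$0\le z\le1,\qquad W\le C_0G,\qquad\rho|\nabla W|\le C_0W,\qquad W\ge K\rho^2(1+|dg\,\nabla E|).$$
*The same $K$ and $\varepsilon$ work for every enlargement of $g$.*

*Proof.* Along a section with $0\le z\le1$ we have
$$\partial_uF-dE-z\,dW=W\,dz-\langle\nabla_wF,dw\rangle .$$
By Lemma 2.2 the left-hand side, applied to $\xi$, is at most $(G+W)|dg\,\xi|$ in modulus. At the times in question (3.2) therefore gives
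$$Wz'\le G\,(C\eta-G/\rho^2),$$
and (3.1) gives $|V+\nabla E|\le3\rho\eta+CG/\rho$. For small $\varepsilon$ the latter estimate implies
$$\eta\le2(1+|dg\,\nabla E|)+C\varepsilon\frac G{\rho^2}\le\Big(\frac{2C_0}K+C\varepsilon\Big)\frac G{\rho^2}.$$
Choose $K$ large and $\varepsilon$ small. ∎

We will use the following elementary fact. If $z$ is absolutely continuous and $z'<0$ at almost every time at which $z$ lies in a given open interval, then $z$ passes any value in that interval at most once.

**Lemma 5.3 (Drift between barriers).** *Let $u$ be remote, let $K\ge1$, and let $\beta$ be a linear map on $T_u\mathcal U$ with $|dg\,\xi|\le|\beta\xi|$ and $\rho\|\beta\|\le\varepsilon$. Let $a\le b$ and assume that*
$$W_i\le K\rho^2(1+|\beta\nabla E_i|)\quad(a\le i<b),\qquad E_a-\tfrac23W_{a-1}\le F\le E_b+\tfrac23W_b,$$
*where $W_0=W_q=\infty$. If $\varepsilon$ is small in terms of $K$, then*
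$$|V+\nabla E_a|\le C\Big(\frac G\rho+\rho(1+|\beta V|)\Big).$$
*The constant depends on $K$ but not on $\varepsilon$.*

*Proof.* Put $W=E_b-E_a$. Summing the hypotheses and using Lemma 5.1 gives $W\le C\rho^2(1+|\beta\nabla E_a|)+C\varepsilon W$. The last term can be absorbed.

The distance from $F$ to $[E_a,E_b]$ is at most $2\min_i|F-E_i|\le CG$. Hence $|F-E_a|\le CG+W$. By (3.1) and Lemma 5.1,
$$|V+\nabla E_a|\le C\Big(\frac G\rho+\rho\eta+\rho(1+|\beta\nabla E_a|)\Big).$$
Insert $\rho|\beta\nabla E_a|\le\rho|\beta V|+\varepsilon|V+\nabla E_a|$ and absorb once more. ∎

Put $z_i=(F-E_i)/W_i$. If $\frac13\le z_i\le\frac23$, then $W_i\le CG$ by Lemma 3.3. So Lemma 5.2 applies to each pair $(E_i,W_i)$ over remote points.

Given a tuple $g_*$, let $g$ contain $g_*$, the tuples from these applications, and the tuple of Proposition 4.1. With $K$ from Lemma 5.2, call the $i$-th gap *wide* at $u$ if
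$$W_i\ge K\rho^2(1+|dg\,\nabla E_i|).$$

**Proposition 5.4.** *There exists an exceptional set $Z$ with the following properties.*

1. *(i) Wideness of each gap is constant on the components of $\mathcal U\setminus Z$.*
2. *(ii) If the $i$-th gap is wide, then $z_i'<0$ at almost every time at which $u$ is remote and $\frac13\le z_i\le\frac23$.*
3. *(iii) Every remote arc satisfies $\int(G/\rho^2+\eta)\,dt\le C$. In particular, $w$ and $g(u)$ have bounded length along it.*

*Proof.* Fix a small $\varepsilon$. Choose $Z$ so that (i), (2.2), and all preceding estimates hold, and so that each function $dg_l\nabla E_i$ has constant sign on each component. Then (ii) is Lemma 5.2.

By (ii), a remote arc splits into at most $q$ subarcs on which no $z_i$ belonging to a wide gap passes $\frac12$. On each subarc Lemma 5.3 applies with $\beta=dg$ and fixed $a,b$. It gives
$$|(g_l\circ u)'+dg_l\nabla E_a|\le C\varepsilon\,(G/\rho^2+\eta).$$
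Since $g_l$ is bounded and $dg_l\nabla E_a$ has constant sign, we conclude that
$$\int\eta\le C+C\varepsilon\int(G/\rho^2+\eta)\le C+C\varepsilon\int\eta ,$$
where the last step is Proposition 4.1. The integrals are finite and the constants do not depend on $\varepsilon$. So $\int\eta\le C$ for small $\varepsilon$, and (iii) follows. ∎

## 6 Upper bounds for the number of passages across a horn

In the sphere chart, Proposition 5.4 gives no information near finitely many horns. In this section we show that a trajectory cannot travel back and forth across a thick shell around a horn too often.

### 6.1 The geometry of thin tubes

Let $B$ be as in Section 3.2. For a nonempty exceptional set $Z\subseteq\mathbb R^j$ put
$$B_Z=\overline B\cap(Z\times\mathbb R^{n-j}),\qquad d=\operatorname{dist}(\cdot,B_Z).$$
If $j=0$, we put $Z=B_Z=\emptyset$ and $d=\infty$.

The set $B_Z$ is closed, contains $\overline B\setminus B$, and has dimension less than $j$. Since $B$ has bounded slope, $d(y)$ is comparable to $\operatorname{dist}(y,Z)$ for $y\in B$.

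By Lemma 2.1 we can enlarge $Z$ so that the second derivatives of the graph are at most $C/d$ and so that, for finitely many given horns $R$ with $v=\nabla R$,
$$d\,\|dQ\|\le C,\qquad d\,|v|\le CR,\qquad d\,\|dv\|\le C|v|. \tag{6.1}$$
These estimates survive further enlargements of $Z$.

For small $\varepsilon_1$, every $x$ in the *tube* $\{\operatorname{dist}(\cdot,B)<\varepsilon_1d\}$ has a unique nearest point $y\in B\setminus B_Z$. The map $x\mapsto y$ is $C^1$ with bounded derivative, and $d(x)$ is comparable to $d(y)$. We write $r=|x-y|$. Horns and $d$ are evaluated at $y$ unless stated otherwise.

**Lemma 6.1.** *Let $x$ lie in the tube and assume $r\le R\le\varepsilon_1d$. Then $x$ has coordinates $(\hat y,w)$ in the cap chart of $R$. They are $C^1$-functions of $x$ and satisfy*
$$|\hat y-y|\le C\varepsilon_1R,\qquad\big||w|-r/R\big|\le C\varepsilon_1 .$$
*If $r=R$, then $(\hat y,w)=(y,\theta)$.*

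*Proof.* Rescale by $R(y)$ around $y$. Consider the cap map and the map $(\hat y,w)\mapsto\hat y+R(\hat y)Q(\hat y)w$ on the set $|\hat y-y|\le4R(y)$, $|w|\le2$. By (6.1), both are $C\varepsilon_1$-close in $C^1$ to the same linear isometry. So both are diffeomorphisms onto their images, and the transition map between them is close to the identity. It fixes $\{|w|=1\}$ pointwise and therefore preserves the two sides of this hypersurface. ∎

Fix a tuple $g_*$ on the sphere chart. Let $g$ and $Z_1$ be given by Proposition 5.4. After enlarging $Z$, the part of $Z_1$ with $y\in Y$ and $r>0$ lies in the union of $Z\times\mathbb R$ and the graphs of horns $R_1\ge\dots\ge R_k$. Put $R_0=\infty$. By (6.1),
$$(y,r)\text{ is remote from }Z_1\quad\text{if }0<r\le C\varepsilon_1d\text{ and }r\notin(R_a/2,2R_a)\text{ for all }a. \tag{6.2}$$

### 6.2 Gluing barriers across a horn

**Proposition 6.2.** *There exist $\Lambda\ge2$ and an enlargement of $Z$ such that the following holds for small $\varepsilon_1$ and for every further enlargement of $Z$. Let $1\le a\le k$, and consider a time interval on which $\gamma$ lies in the tube and*
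$$r\le R_{a-1}/2,\qquad\Lambda R_a\le R_{a-1}/2,\qquad\Lambda R_a\le\varepsilon_1d .$$
*Then this interval splits into boundedly many subintervals, on each of which either $r\ge2R_a$ throughout or $r\le\Lambda R_a$ throughout.*

*Proof.* It suffices to treat each $a$ separately. Write $R=R_a$ and $\tau=\log(r/R(y))$. The form $d\tau$ is definable, and $1\le r|\nabla\tau|\le2$ at all points that we consider. The symbols $E_i$, $W_i$, $G$, $V$, and the word "wide" refer to the sphere chart with the tuple $g$.

*Step 1: barriers in the caps.* Consider the cap charts of the horns $\lambda R$, with $\lambda>0$ a parameter. Let $\tilde q$ bound their numbers of levels. Put
$$E_i^\lambda(y)=E_i(y,\lambda R(y)),\qquad W_i^\lambda(y)=W_i(y,\lambda R(y)),\qquad z_i^\lambda=\frac{F-E_i^\lambda}{W_i^\lambda},$$
where in the last formula $F$ is the potential in the cap chart.

Divide $(\frac13,\frac23)$ into $\tilde q+1$ equal open intervals. Given $u=(y,r)$ with $W_i>0$, set $\lambda=r/R(y)$. At least one of the intervals contains none of the values of $z_i^\lambda$ that correspond to the levels of the cap over $y$. Let $T_i(u)$ be the middle third of the first such interval.

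By Lemma 3.3, the condition "$W\le C_0G$" of Lemma 5.2 holds in the cap over $y$ wherever $z_i^\lambda\in T_i(u)$. By Lemma 5.1, the condition "$\rho|\nabla W|\le C_0W$" holds as well if $u$ is remote from $Z_1$. Here $C_0$ is a fixed constant. Apply Lemma 5.2 to all pairs $(E_i^\lambda,W_i^\lambda)$ with this $C_0$. We obtain tuples $g^\lambda$, exceptional sets $Z^\lambda$, and a constant $\tilde K$. Put
$$g^\sharp(y,r)=\big(g(y,r),\,g^{r/R(y)}(y)\big),$$
extended by zero where it is undefined.

Proposition 5.4(iii), applied to the sphere chart and $g^\sharp$, gives $Z_2\supseteq Z_1$ such that
$$\int\Big(\frac G{r^2}+1+|dg^\sharp V|\Big)dt\le C_1\quad\text{on arcs remote from }Z_2. \tag{6.3}$$

Let $\varepsilon>0$ be a small constant, to be fixed in Step 2, and put $\beta=(dg^\sharp,\varepsilon\,d\tau)$. Call the $i$-th gap *sealed* at $u$ if it is wide and
$$W_i\ge2\tilde Kr^2(1+|\beta\nabla E_i|).$$
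Enlarge $Z_2$ so that:

- it contains $\{(y,r):y\in Z^{r/R(y)}\}$;
- $r\|dg^\sharp\|\le\varepsilon$ at remote points;
- sealedness, the intervals $T_i$, and the signs of the functions $d\tau\,\nabla E_i$ are constant on the components of its complement.

The base of the cap chart is isometric to the graph of $\lambda R$, which is a level set of $\tau$. So $\nabla E_i^\lambda$ is the tangential part of $\nabla E_i$, and the normal part has length at most $r|d\tau\,\nabla E_i|$. At points remote from $Z_2$ we obtain
$$|dg^\lambda\nabla E_i^\lambda|\le|dg^\sharp\nabla E_i|+\varepsilon|d\tau\,\nabla E_i|\le2|\beta\nabla E_i| .$$
All hypotheses of Lemma 5.2 are now verified for a sealed gap. Thus, along an arc $(\hat y,w)$ in the cap chart of $\lambda R$,
$$(z_i^\lambda)'<0\quad\text{almost everywhere on }\{z_i^\lambda\in T_i\}, \tag{6.4}$$
provided that $(\hat y,\lambda R(\hat y))$ is remote from $Z_2$ and the $i$-th gap is sealed there.

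*Step 2: between sealed gaps the radial motion has one direction.* Consider an arc in the sphere chart that is remote from $Z_2$. Assume that $z_i$ stays on one side of the midpoint of $T_i$ for every sealed gap $i$.

Every unsealed gap satisfies the first hypothesis of Lemma 5.3 for $\beta$, with the constant $\max\{K,2\tilde K\}$. That lemma gives an index $l$, determined by the sides on which the $z_i$ lie, such that
$$|\tau'+d\tau\,\nabla E_l|\le C\Big(\frac G{r^2}+1+|dg^\sharp V|\Big)+C\varepsilon|\tau'| .$$
Fix $\varepsilon$ so small that $C\varepsilon\le\frac12$ and Lemmas 5.2 and 5.3 apply.

If $d\tau\,\nabla E_l\le0$, then the negative part of $\tau'$ is at most $2C(G/r^2+1+|dg^\sharp V|)$. By (6.3), $\tau$ then drops by at most $C_2=2CC_1$ along the arc. If $d\tau\,\nabla E_l\ge0$, then in the same way $\tau$ rises by at most $C_2$.

*Step 3: choice of a shell.* Fix $D>e^{C_2}$. Enlarge $Z$ so that $Z_2$ is covered, as above, by $Z\times\mathbb R$ and the graphs of $k_2$ horns satisfying (6.1). The intervals $[\lambda R/2,\,2D\lambda R]$ with
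$$\lambda\in\{(8D)^s:1\le s\le k_2+1\}$$
are disjoint. So for each $y$ one of them contains the value of none of these horns. Enlarge $Z$ so that the corresponding $\lambda$ can be chosen constant on each component of $Y\setminus Z$. Put $\Lambda=2D(8D)^{k_2+1}$.

On the given time interval $y$ stays in one component of $Y\setminus Z$, so $\lambda$ is fixed. Over this component the *shell*
$$\lambda R\le r\le D\lambda R$$
lies in one component of the complement of $Z_2$. Its points are remote from $Z_2$ wherever $\Lambda R\le2\varepsilon_1d$. We use the sealed gaps and the intervals $T_i$ of this component.

*Step 4: gluing.* For each sealed gap define along $\gamma$
$$\hat z_i=\begin{cases}z_i(y,r,\theta)&\text{if }r\ge\lambda R,\\ z_i^\lambda(\hat y,w)&\text{if }r\le\lambda R.\end{cases}$$
By Lemma 6.1 the two expressions agree when $r=\lambda R$. Hence $\hat z_i$ is absolutely continuous.

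When $r\ge\lambda R$, the base point is remote from $Z_1$ by (6.2). It lies in the same component of the complement of $Z_1$ as the shell, so the gap is wide there and Proposition 5.4(ii) applies. When $r\le\lambda R$, we can use (6.4). Therefore $\hat z_i'<0$ almost everywhere on $\{\hat z_i\in T_i\}$, and $\hat z_i$ passes the midpoint of $T_i$ at most once.

Cut the time interval at these passages, of which there are fewer than $q$. On each resulting piece, Step 2 applies with one and the same $l$ to every subarc contained in the shell. Since $\log D>C_2$, either inward or outward crossings of the shell are impossible on that piece. So the shell is crossed at most once per piece. As $2R\le\lambda R$ and $D\lambda R\le\Lambda R$, the claim follows. ∎

## 7 Non-oscillation of GF trajectories

In this section we carry out the induction on dimension and deduce the remaining results of the introduction.

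### 7.1 Bounded variation of definable functions

**Theorem 7.1.** *Let $B\subseteq\mathbb R^n$ be closed and definable with $\dim B<n$, let $\Omega\subseteq\mathbb R^n\setminus B$ be open and definable, and let $h\colon\Omega\to[-1,1]$ be definable and locally Lipschitz. Assume that $\operatorname{dist}(\cdot,B)\,|\nabla h|\le C$ almost everywhere. Then*
$$\int_{\gamma^{-1}(\Omega)}|(h\circ\gamma)'|\,dt\le C .$$

*Proof.* We argue by induction on $j=\dim B$. If $B=\emptyset$, then $h$ is locally constant and there is nothing to prove.

*Step 1: reductions.* By Fubini's theorem, for almost every $\xi\in\mathbb R^n$ the curve $\gamma+\xi$ spends no time in the null set on which $h$ fails to be $C^1$. Variation on compact intervals is lower semicontinuous as $\xi\to0$. We may therefore replace $h$ and $B$ by their translates, with $\xi$ a parameter, and assume that $h$ is $C^1$.

Next, $B$ is the union of a closed set of dimension less than $j$ and boundedly many graphs as in Section 3.2, up to permutations of the coordinates. To see this, choose at each smooth point a coordinate $j$-plane onto which the tangent space projects with maximal Jacobian, and apply cell decomposition.

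The open sets on which the distance to one of these pieces is less than $2\operatorname{dist}(\cdot,B)$ cover $\Omega$. So we may assume that $B$ is a single graph and that $\Omega\cap\overline B=\emptyset$. By monotone convergence we may also assume that $\operatorname{dist}(\cdot,B)>\delta$ on $\Omega$, where $\delta>0$ is a parameter.

*Step 2: charts.* In any chart, apply (2.3) to $H=h\circ\Phi$ and use the resulting tuple as $g_*$ in Proposition 5.4. With (3.2) we obtain:

$(*)$ *Along a remote arc, $w$ has bounded length. The times in $\gamma^{-1}(\Omega)$ at which $\rho|\nabla h|\le C$ contribute a bounded amount to $\int|(h\circ\gamma)'|$.*

Use this first for the sphere chart. We get horns $R_1\ge\dots\ge R_k$ as in Section 6.1, and we include the constant $\delta$ among them. Take $\Lambda$ and $Z$ from Proposition 6.2.

Then use $(*)$ for the cap charts of the horns $\Lambda R_a$, and add their exceptional sets to $Z$. Arrange also that each condition $2\Lambda R_a\le R_{a-1}$ has constant truth value on the components of $Y\setminus Z$. Finally choose $\varepsilon_1$ small in terms of $\Lambda$, and $\varepsilon_2$ much smaller than $\varepsilon_1/\Lambda$.

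*Step 3: confinement to a thin tube.* For $j=0$ this step is void, and we take $a=0$ below. For $j\ge1$ consider
$$\chi(x)=\min\Big\{1,\frac{\operatorname{dist}(x,B)+\delta}{\varepsilon_2\,d(x)}\Big\}.$$
This function equals $1$ near $B_Z$ and satisfies $d\,|\nabla\chi|\le C$. By the induction hypothesis, $\chi\circ\gamma$ has bounded variation. So $[0,1]$ splits into boundedly many intervals on which either $\chi\ge\frac12$ throughout or $\chi<1$ throughout.

On an interval of the first kind, $\operatorname{dist}(\gamma,B)\ge\varepsilon_2d(\gamma)/4$ whenever $\gamma\in\Omega$. On $\Omega\cap\{\operatorname{dist}(\cdot,B)>\varepsilon_2d/5\}$ we have $d\,|\nabla h|\le C$. Hence the induction hypothesis bounds the contribution of these intervals.

On an interval of the second kind, $\gamma$ lies in the tube, $r\le C\varepsilon_2d$, and $y$ stays in one component of $Y\setminus Z$. By (6.1), the functions $\min\{1,\Lambda R_a/(\varepsilon_1d)\}$ have gradient at most $C/d$ on the tube. We apply the induction hypothesis to them and subdivide further. We may then assume for each $a$ that either $\Lambda R_a\le\varepsilon_1d$ throughout or $\Lambda R_a\ge\varepsilon_1d/2$ throughout.

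Let $a$ be the largest index for which the second alternative holds, and let $a=0$ if there is none. By the choice of $\varepsilon_2$,
$$r\le R_a/2,\qquad\Lambda R_l\le\varepsilon_1d\quad\text{for all }l>a. \tag{7.1}$$

*Step 4: descent through the horns.* We show by downward induction on $a$ that an interval on which (7.1) holds contributes a bounded amount. If $a=k$, then $r<\delta$ and the interval does not meet $\gamma^{-1}(\Omega)$.

Let $a<k$. If $2\Lambda R_{a+1}>R_a$, then $r\le\Lambda R_{a+1}$ throughout. Otherwise Proposition 6.2 splits the interval into boundedly many pieces on which either $2R_{a+1}\le r\le R_a/2$ or $r\le\Lambda R_{a+1}$.

Pieces of the first kind are remote arcs in the sphere chart by (6.2), and $r|\nabla h|\le C$ on them. They are covered by $(*)$.

It remains to treat intervals with $r\le\Lambda R_{a+1}$. By Lemma 6.1 such an interval is an arc in the cap chart of $\Lambda R_{a+1}$, and this arc is remote because $\Lambda R_{a+1}\le\varepsilon_1d$. By $(*)$, $w$ has bounded length. Since $|w|$ differs from $r/(\Lambda R_{a+1})$ by at most $C\varepsilon_1$, the interval splits into boundedly many pieces on which either $r\ge R_{a+1}/4$ or $r\le R_{a+1}/2$.

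On the former pieces $\rho|\nabla h|\le C\Lambda$, so $(*)$ applies. On the latter pieces (7.1) holds with $a+1$ in place of $a$. ∎

### 7.2 Proofs of the main results

*Proof of Theorem 1.1.* By cell decomposition, $A$ is a Boolean combination of boundedly many closed definable sets. So we may assume that $A$ is closed and nonempty. For a parameter $\delta>0$ put
$$h=\min\{1,\operatorname{dist}(\cdot,A)/\delta\}.$$
Lemma 2.1(i) gives an exceptional set $B\subseteq\mathbb R^n$ with $\operatorname{dist}(\cdot,B)|\nabla h|\le C$ off $B$.

For almost every $\xi$, the curve $\gamma+\xi$ spends no time in $B$. Theorem 7.1, applied to $h(\cdot+\xi)$ and $B-\xi$, bounds the total variation of $h(\gamma+\xi)$. Letting $\xi\to0$ shows that the variation of $h\circ\gamma$ is at most $C$, uniformly in $\delta$.

Suppose that $\gamma^{-1}(A)$ has at least $N$ components. Then there are times $t_1<s_1<t_2<\dots<t_N$ with $\gamma(t_i)\in A$ and $\gamma(s_i)\notin A$. For $\delta<\min_i\operatorname{dist}(\gamma(s_i),A)$ the variation of $h\circ\gamma$ is at least $2(N-1)$. Hence $N\le1+C/2$. ∎

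*Proof of Corollary 1.3.* Partition the domain of $f$ into boundedly many definable $C^1$-manifolds on each of which $h$ is $C^1$. Split each of them into three parts: the two sets on which $\nabla f$ is tangent to the manifold and $dh(\nabla f)$ is positive or negative, and the remainder.

By Theorem 1.1, the time interval consists of boundedly many intervals on which $\gamma$ stays in one part. On such an interval $\gamma'=-\nabla f$ is tangent to the manifold almost everywhere. So $(h\circ\gamma)'$ does not change sign, and $h\circ\gamma$ is monotone. For the last claim, apply this to the bounded definable components of $\nabla f/|\nabla f|$. ∎

*Proof of Corollary 1.4.* We use the reduction to the Euclidean case from [13, Section 9]. By the Janet–Cartan theorem [2], every point of $M$ has a neighbourhood with an analytic isometric embedding into a Euclidean space. Let $\pi$ be the nearest-point retraction onto the image. Along the image, the Euclidean gradient of $f\circ\pi$ equals the Riemannian gradient of $f$.

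On a small ball, $f\circ\pi$ and the image of $A$ are definable in $\mathbb R_{\mathrm{an}}$, which is polynomially bounded [1, 6]. Since $\gamma$ converges, $[0,\infty)$ is a finite union of intervals, each of which is mapped into one such ball. Theorem 1.1 and Corollary 1.3 apply on each of them. ∎
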